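\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SOC}{\textup{SOC}}
\newcommand{\EXP}{\textup{EXP}}
\DeclareMathOperator{\rank}{rank}

\title[Exact and Approximate Cone Lifts]
{Exponential Gaps between \\ Exact and Approximate Cone Lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that exact lifts can be far larger than approximate lifts of very
high accuracy. We construct a $0/1$ polytope in $\RR^n$ and a family of valid
inequalities with small integer coefficients such that, for every
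$\eps$, a linear lift of size polynomial in $n$ and $\log(1/\eps)$ enforces
all the inequalities up to $\eps$. Enforcing them exactly requires size
$2^{n^c}$, even over products of arbitrary convex cones of dimension $n^c$.
We also show that the polyhedral approximation of the second order cone cannot
be made exact on polytopes: there are explicit polymatroids with second order
cone lifts of quadratic size whose linear lifts all have exponential size.
The same construction gives polytopes with small exponential cone lifts and no
small semidefinite lifts.
\end{abstract}

\maketitle

\section{Introduction}

The cost of optimizing over a convex set often depends on how the set is
written down. Given a closed convex cone $K$, a {\em $K$-lift} of
$C\subset\RR^n$ is a description $C=\pi(K\cap L)$, where $L$ is an affine
subspace and $\pi$ is a linear map. Orthants give linear programs, and
second order cones and cones of positive semidefinite (psd) matrices give the
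other standard models of conic optimization.

The {\em slack matrix} of a polytope records the value of each facet inequality
at each vertex. The {\em nonnegative rank} $\rank_+(S)$ of a matrix $S$ is the
least number of nonnegative rank one matrices that sum to $S$. The two notions
are tied together by the following result.

\begin{theorem}\cite{Yan}
A polytope of positive dimension with slack matrix $S$ has an $\RR^r_+$-lift
if and only if $\rank_+(S)\le r$.
\end{theorem}

Gouveia, Parrilo and Thomas extended this to arbitrary cones \cite{GPT1} and
then made it robust \cite{GPT2}. They showed that an approximate factorization
of a slack matrix gives an approximate lift, with one extra second order cone,
whose error is bounded by that of the factorization. Their results also cover
a polytope $P$ contained in a polyhedron $Q$. Such a pair models an
optimization problem: $P$ is spanned by the feasible solutions, and $Q$ has one
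inequality for each objective function of interest \cite{BFPS}.

This leaves the question of whether a small enough error can be removed
altogether. For a fixed matrix it can, since the matrices of nonnegative rank
at most $r$ form a closed set. For integer data one might hope that
polynomially many correct digits suffice, as they do when one solves a linear
program. Our main result is that they do not. For
$Q=\{u:\ell_x(u)\ge0\ \forall x\}$, with the $\ell_x$ affine, write
$Q_\eps:=\{u:\ell_x(u)\ge-\eps\ \forall x\}$.

\begin{theorem}\label{thm:main}
There are constants $c,c'>0$ such that the following holds for infinitely many
$n$. There are an explicit $0/1$ polytope $P\subset\RR^n$ and an explicit
polyhedron $Q\supseteq P$, whose inequalities are tight on $P$ and have integer
coefficients of absolute value at most $n$, with these properties.
\begin{enumerate}
\item For every $0<\eps\le1/2$, some set $C$ with
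$P\subseteq C\subseteq Q_\eps$ has an $\RR^r_+$-lift with
$r\le n^2\,(\log_2(1/\eps))^{c'}$.
\item If a set $C$ with $P\subseteq C\subseteq Q$ has a
$K_1\times\cdots\times K_r$-lift, where the $K_i$ are arbitrary closed convex
cones of dimension at most $n^c$, then $r\ge2^{n^c}$.
\end{enumerate}
\end{theorem}

In matrix terms, we obtain a nonnegative integer matrix $S$ with entries at
most $n$ and rank at most $n+1$ such that, with $J$ the all-ones matrix,
\[
\rank_+(S+\eps J)\le n^2(\log_2(1/\eps))^{c'}
\quad\text{and}\quad \rank_+(S)\ge2^{n^c}.
\]
So the nonnegative rank of $S$ only becomes visible at doubly exponentially
small errors. Part (2) covers linear lifts, exponential and power cones, and psd
blocks of order up to $n^{c/2}$. It also covers the lifts over
$\RR^r_+\times\SOC_k$ used in \cite{GPT2}, since the $k$-dimensional second
order cone $\SOC_k$ has a lift by at most $k$ copies of $\SOC_3$.

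There is a second place where one might hope to remove an error. Ben-Tal and
Nemirovski \cite{BTN} showed that $\SOC_3$ has $\eps$-approximations with
linear lifts of size $O(\log(1/\eps))$. If the set being lifted is a polytope,
can the second order cones be eliminated exactly at polynomial cost? They cannot.
Let $\EXP\subset\RR^3$ be the exponential cone, the closure of
$\{(s,t,u):t>0,\ te^{s/t}\le u\}$.

\begin{theorem}\label{thm:curved}
For every $n\ge1$ there are $n$-dimensional polytopes $P'$ and $P''$ such that:
\begin{enumerate}
\item $P'$ has an $\RR_+^{O(n^2)}\times(\SOC_3)^{14n}$-lift, and every
$\RR^r_+$-lift of $P'$ has $r\ge\sqrt{(2^n-1)/(6n)}$;
\item $P''$ has an $\RR_+^{O(n^2)}\times\EXP^{14n}$-lift, and every $K$-lift of
$P''$ with $K\subset\RR^D$ semialgebraic over $\QQ$ has
$D\ge\sqrt{(2^n-1)/3}$. In particular, its psd lifts need matrices of order
$\Omega(2^{n/4})$.
\end{enumerate}
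\end{theorem}

Both polytopes are familiar. The first is a square root polymatroid of the
kind used in mean-risk optimization \cite{AN}, and the second is the capacity
region of a Gaussian multiple access channel \cite{TH}. Unlike the pair in
Theorem~\ref{thm:main}, they have irrational coordinates. Gaps between linear
and psd lifts of polytopes are discussed in \cite{FGPRT,FSP}; part (1) shows
that $2\times2$ blocks already produce an exponential one.

To our knowledge, the earlier superpolynomial lower bounds for explicit integer
slack matrices either use only the zero pattern or survive a perturbation of
the matrix. Examples of the second kind are \cite{BFPS,LRS,KMR} and the recent
psd bounds \cite{OAI,KL}. Neither kind of argument can give
Theorem~\ref{thm:main}(2); see Remark~\ref{rem:barrier}. The closest work on
the effect of small errors that we know of is by Rothvo\ss\ \cite{Rot}, who
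rounds exact lifts to approximate ones with small coefficients, and by
Hrube\v{s} \cite{Hru}, who relates the nonnegative rank of shifted matrices to
monotone computation.

\subsection{Organization of the paper}
In Section~\ref{sec:approx} we build the pair $P,Q$ and its approximate lifts.
The starting point is an unsatisfiable system of local equations for which
multipliers of degree $D$ derive a contradiction up to an error that is doubly
exponentially small in $D$. We turn it into a nonnegative function $f$ whose
certificates of nonnegativity behave in the same way.

In Section~\ref{sec:exact} we show that $f$ has no exact certificate of low
degree, and transfer this to lifts. The transfer,
Theorem~\ref{thm:lifting}, applies to any function and is the main tool of the
paper. It is a rank argument, so the sizes of the entries play no role in it.

Section~\ref{sec:curved} proves Theorem~\ref{thm:curved} and can be read
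independently. We close with the cases that our results leave open.

\section{From approximate refutations to approximate lifts}\label{sec:approx}

\subsection{Nested pairs and pattern matrices}
Let $P\subset\RR^n_+$ be a polytope with vertices $p_b$, and let
$Q=\{u:\ell_x(u)\ge0\ \forall x\}$ contain $P$. Assume that each $\ell_x$
vanishes at some vertex. The slack matrix of the pair is
$S(x,b):=\ell_x(p_b)$. We need the following form of the factorization theorem
of \cite{GPT1,BFPS}.

\begin{lemma}\label{lem:pair}
\begin{enumerate}
\item If $\rank_+(S+\eps J)\le r$, then some $C$ with
$P\subseteq C\subseteq Q_\eps$ has an $\RR_+^{n+r}$-lift.
\item If some $C$ with $P\subseteq C\subseteq Q$ has a
$K_1\times\cdots\times K_r$-lift with $\dim K_i\le k$, then $S$ is a sum of $r$
nonnegative matrices of rank at most $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), write $S(x,b)+\eps=\langle a_x,z_b\rangle$ with $a_x,z_b\in\RR^r_+$.
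Let $C$ be the set of $u\in\RR^n_+$ for which some $z\in\RR^r_+$ satisfies
$\ell_x(u)+\eps=\langle a_x,z\rangle$ for all $x$.

For (2), let $C=\pi(K\cap L)$ and let $F$ be the smallest face of $K$ containing
$K\cap L$. Then $F=F_1\times\cdots\times F_r$ with $F_i$ a face of $K_i$, and $L$
meets the relative interior of $F$. The minimum of $\ell_x\circ\pi$ on $F\cap L$
is zero. Conic duality in the span of $F$ therefore gives $a_x\in F^*$ with
$\ell_x(\pi(z))=\langle a_x,z\rangle$ on $F\cap L$. Choose $z_b\in F\cap L$
with $\pi(z_b)=p_b$. Then $S(x,b)=\sum_i\langle a_{x,i},z_{b,i}\rangle$, and
each summand is a nonnegative matrix of rank at most $k$.
\end{proof}

Our slack matrices are {\em pattern matrices} \cite{She}. Given
$f:\{0,1\}^N\to\RR$, put $m:=N^8$. For $x\in[m]^N$ and a table
$b\in\{0,1\}^{N\times m}$, define
\[
b[x]:=(b_{1,x_1},\dots,b_{N,x_N}),\qquad S_f(x,b):=f(b[x]).
\]
A {\em $k$-junta} is a function of at most $k$ of the variables, and a
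{\em conical $k$-junta} is a sum of nonnegative $k$-juntas. The degree of a
function on the cube is the degree of its multilinear polynomial.

\begin{lemma}\label{lem:junta}
If $f$ is a conical $k$-junta, then $\rank_+(S_f)\le(2Nm+1)^k$.
\end{lemma}

\begin{proof}
The function $f$ is a nonnegative combination of indicators of subcubes
$\{z:z_I=\gamma\}$ with $|I|\le k$. The pattern matrix of such an indicator is
the sum, over $\bar x\in[m]^I$, of the rank one matrices
$\one[x_I=\bar x]\cdot\one[b[\bar x]=\gamma]$. There are at most $(2Nm+1)^k$
triples $(I,\bar x,\gamma)$.
\end{proof}

\subsection{Grids}
We will replace equations between long sums by equations in a few variables.

\begin{definition}\label{def:grid}
Let $\alpha_1,\dots,\alpha_p,\beta_1,\dots,\beta_q$ be $0/1$-valued functions,
with $p,q\ge2$. The {\em grid} for the equation $\sum\alpha_u=\sum\beta_v$ has
new Boolean variables $s_{u,v}$ for $u\in[p]$, $v\in[q-1]$, and $t_{u,v}$ for
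$u\in[p-1]$, $v\in[q]$. With the conventions $s_{u,0}=t_{0,v}=0$,
$s_{u,q}=\alpha_u$ and $t_{p,v}=\beta_v$, its {\em cells} are the functions
\[
g_{uv}:=(s_{u,v}-s_{u,v-1})-(t_{u,v}-t_{u-1,v}),\qquad u\in[p],\ v\in[q].
\]
\end{definition}

The cells are integer valued, and their sum telescopes to
$\sum\alpha_u-\sum\beta_v$. Now take a matching, not necessarily perfect,
between $\{u:\alpha_u=1\}$ and $\{v:\beta_v=1\}$, with edge indicators $e_{uv}$.
We {\em fill in the grid from the matching} by giving the new variables the
values $s_{u,v}=\sum_{v'\le v}e_{uv'}$ and $t_{u,v}=\sum_{u'\le u}e_{u'v}$. Then
\begin{equation}\label{eq:fill}
g_{uv}=\one[v=q]\Big(\alpha_u-\sum_{v'}e_{uv'}\Big)
-\one[u=p]\Big(\beta_v-\sum_{u'}e_{u'v}\Big).
\end{equation}
In particular, if the two sums are equal, a perfect matching makes all cells
vanish.

\subsection{An unsatisfiable system}
Fix an integer $w\ge24$. For $0\le j\le w^2$ take a block of Boolean variables
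$\xi_{j,1},\dots,\xi_{j,w}$, and put $X_j:=\sum_u\xi_{j,u}$. For $j\ge1$ let
$j^*$ be the largest multiple of $w$ that is smaller than $j$. Consider the
equations
\begin{equation}\label{eq:tower}
X_0=2w,\qquad X_j=X_{j-1}X_{j^*}\quad(1\le j\le w^2).
\end{equation}
The first equation is already unsatisfiable. The others serve to shorten
approximate proofs of this fact. A similar use of repeated squaring to create
large coefficients appears in \cite{OD}.

Let $G_j$ be the set of cells of a grid for the $j$th equation. Here
$\alpha_u=\xi_{j,u}$. The $\beta_v$ are $2w$ copies of the constant $1$ if
$j=0$, and the $w^2$ products $\xi_{j-1,u}\,\xi_{j^*,u'}$ if $j\ge1$. Put
$G:=\bigcup_jG_j$. Each $g\in G$ is a $5$-junta of degree at most two.

Over the reals, \eqref{eq:tower} has the solution $c_0:=2w$,
$c_j:=c_{j-1}c_{j^*}$. By induction,
\[
c_j\ge(2w)^{j+1}\quad\text{and}\quad c_{kw}=(2w)^{(w+1)^k}.
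\]
Write $\|q\|_1$ for the sum of the absolute values of the coefficients of a
polynomial $q$. This norm is submultiplicative.

\begin{lemma}\label{lem:refute}
For $1\le D\le w$ there are polynomials $q_g$ of degree at most $D$ with
$\|q_g\|_1\le1$ such that
\[
1=\frac{X_{Dw}}{c_{Dw}}-\sum_{g\in G}q_g\,g .
\]
\end{lemma}

\begin{proof}
Put $\tau_j:=X_j/c_j$ and $\eta_j:=c_j^{-1}\sum_{g\in G_j}g$. Then
$\eta_0=\tau_0-1$, and $\eta_j=\tau_j-\tau_{j-1}\tau_{j^*}$ for $j\ge1$. Hence
\[
1-\tau_j=(1-\tau_{j-1})+\tau_{j-1}(1-\tau_{j^*})-\eta_j\qquad(j\ge1).
\]
Summing over $kw<j\le(k+1)w$, where $j^*=kw$, gives
\[
1-\tau_{(k+1)w}=\Lambda_k\,(1-\tau_{kw})-\sum_{j=kw+1}^{(k+1)w}\eta_j,
\qquad \Lambda_k:=1+\sum_{j=kw}^{(k+1)w-1}\tau_j .
\]
Iterating from $1-\tau_0=-\eta_0$, we obtain
\[
1-\tau_{Dw}=-\sum_{j=0}^{Dw}\eta_j\prod_{j/w\le k<D}\Lambda_k .
\]
For $g\in G_j$ let $q_g$ be the product above divided by $c_j$ if $j\le Dw$, and
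let $q_g=0$ otherwise. Each $\Lambda_k$ is affine, and the product has norm at
most $\exp(\sum_jw/c_j)\le\exp(w/(2w-1))<3\le c_j$.
\end{proof}

\subsection{Approximation quality}
We now define the function behind Theorem~\ref{thm:main}. Take further Boolean
variables $y_1,\dots,y_{2w}$ and put $Y:=\sum_uy_u-w$. For each $g\in G$ take a
separate grid, with its own new variables, for the equation $\sum_uy_u=w$. The
right side is written as a sum of $w$ ones. Let $H_g$ be the set of its cells.
These are $4$-juntas, and
\begin{equation}\label{eq:copy}
\sum_{h\in H_g}h=Y\qquad\text{for every }g\in G.
\end{equation}
Define
\begin{equation}\label{eq:f}
f:=Y+\sum_{g\in G}\ \sum_{h\in H_g}g^2h^2 .
\end{equation}
Since $|G|=\Theta(w^5)$, this is a function of $N=\Theta(w^7)$ variables, and it
has degree at most $9$. It has zeros: make $Y=0$ and fill in every $H_g$ from a
perfect matching.

The idea is that some $g$ is always nonzero, and if the cells in the
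corresponding $H_g$ vanish then $Y=0$. A certificate of $f\ge0$ has to combine
the identities \eqref{eq:copy}, and for this it needs a refutation of $G$.

\begin{proposition}\label{prop:upper}
\begin{enumerate}
\item $f$ is a conical $(w+9)$-junta. In particular $f\ge0$.
\item If $D\ge1$ and $\eps\ge2^{-w^D}$, then $f+\eps$ is a conical
$(D+9)$-junta.
\end{enumerate}
\end{proposition}

\begin{proof}
Throughout we use that $|gh|\le g^2h^2$, because $gh$ is an integer.

For (1), put $q_g:=1/(2w-X_0)$ for $g\in G_0$ and $q_g:=0$ otherwise. These are
$w$-juntas with $|q_g|\le1/w$, and $1=-\sum_gq_gg$. Multiplying by $Y$ and using
\eqref{eq:copy} gives
\begin{equation}\label{eq:exactcert}
f=\sum_{g\in G}\sum_{h\in H_g}\big(g^2h^2-q_g\,gh\big).
\end{equation}
Every summand is a nonnegative $(w+9)$-junta.

For (2), we may assume $D\le w$ by (1). The same computation with the $q_g$ of
Lemma~\ref{lem:refute} gives
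\[
f+\eps=\Big(\eps+\frac{YX_{Dw}}{c_{Dw}}\Big)
+\sum_{g\in G}\sum_{h\in H_g}\big(g^2h^2-q_g\,gh\big).
\]
Since $\|q_g\|_1\le1$, each term of the double sum is a nonnegative combination
of $g^2h^2$ and of functions $g^2h^2\pm\mu\,gh$, where $\mu$ is a monomial of
degree at most $D$. These are nonnegative $(D+9)$-juntas. Finally,
\[
\|YX_{Dw}/c_{Dw}\|_1\le3w^2\,(2w)^{-(w+1)^D}\le2^{-w^D}\le\eps .
\]
So the first bracket is a nonnegative combination of $1$ and of functions
$1\pm\mu$ with $\deg\mu\le2$.
\end{proof}

\section{From designs to exact lower bounds}\label{sec:exact}

\subsection{Designs}
A nonnegative junta in a certificate for $f$ must vanish at all zeros of $f$.
The following obstruction uses only this fact. The name comes from the dual
objects for Nullstellensatz refutations.

\begin{definition}
A {\em design of order $d$} for $f:\{0,1\}^N\to\RR$ is a linear functional $E$
on the real functions on $\{0,1\}^N$ such that $E[f]\ne0$, and such that
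$E[\one_C\cdot p]=0$ whenever $\deg p\le d$ and $C$ is a subcube of codimension
at most $d$ that contains no zero of $f$.
\end{definition}

We first construct a functional for $G$. It pretends that block $j$ has $c_j$
ones and that each grid is filled in from a random bijection. The ingredients
are the knapsack functional of Grigoriev \cite{Gri} and matchings in the
style of the pigeonhole lower bounds of \cite{BCEIP}.

\begin{lemma}\label{lem:Gdesign}
There is a linear functional $E_0$ on the functions of the variables of $G$ such
that $E_0[1]=1$, and $E_0[gp]=0$ for all $g\in G$ and all $p$ of degree at most
$w/4$.
\end{lemma}

\begin{proof}
Write $(c)_k:=c(c-1)\cdots(c-k+1)$. For a set $T$ of $\xi$-variables, let
$\xi_T$ be their product and let $T_j$ be the part of $T$ in block $j$. Define a
linear functional $\nu$ on the functions of $\xi$ by
\[
\nu(\xi_T):=\prod_j\frac{(c_j)_{|T_j|}}{(w)_{|T_j|}} .
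\]
If $k:=|T_j|<w$, then
\[
\nu(\xi_TX_j)=\Big(k+(w-k)\frac{c_j-k}{w-k}\Big)\nu(\xi_T)=c_j\,\nu(\xi_T).
\]
Applying this at most twice, we see that the two sides of the $j$th equation
satisfy
\begin{equation}\label{eq:count}
\nu\Big(\xi_T\sum_u\alpha_u\Big)=\nu\Big(\xi_T\sum_v\beta_v\Big)
=c_j\,\nu(\xi_T)\qquad\text{if }|T|\le w-2 .
\end{equation}

Let $\Omega$ be the set of pairs $(T,M)$ of the following kind. The set $T$
consists of the $\xi$-variables that equal one. The tuple $M=(M_j)$ has, for
each grid $j$, a possibly partial matching $M_j$ between the $\alpha$'s and the
$\beta$'s that equal one. Order $\Omega$ by inclusion. The functions
$\chi_{T,M}(\omega):=\one[\omega\supseteq(T,M)]$ form a basis of $\RR^\Omega$,
by triangularity. Define
\[
E_0[\chi_{T,M}]:=\frac{\nu(\xi_T)}{\Pi(M)},\qquad
\Pi(M):=\prod_j(c_j)_{|M_j|}.
\]
The denominator is nonzero since $|M_j|\le w<c_j$. Filling in the grids from the
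matchings turns a point of $\Omega$ into an assignment to all variables of $G$.
Through this map, $E_0$ acts on functions of those variables, and $E_0[1]=1$.

On $\Omega$, every grid variable is a sum of edge indicators, and an edge forces
at most three $\xi$-variables to equal one. So a polynomial of degree at most
$w/4$ becomes a combination of functions $\chi_{T,M}$ with
$|T|\le3w/4\le w-4$. By \eqref{eq:fill}, it suffices to show for such $(T,M)$
and every grid $j$ that
\[
E_0\Big[\Big(\alpha_u-\sum_ve_{uv}\Big)\chi_{T,M}\Big]=0
\quad\text{and}\quad
E_0\Big[\Big(\beta_v-\sum_ue_{uv}\Big)\chi_{T,M}\Big]=0 .
\]
Consider the first identity. If $u$ is matched in $M_j$, the function in
brackets is zero. Otherwise put $k:=|M_j|$. For the $k$ matched indices $v$ we
have $e_{uv}\chi_{T,M}=0$ and $\xi_T\beta_v=\xi_T$. For any other $v$ we have
$e_{uv}\chi_{T,M}=\chi_{T',M+uv}$, where $\xi_{T'}=\xi_T\alpha_u\beta_v$. Hence,
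by \eqref{eq:count},
\[
E_0\Big[\sum_ve_{uv}\chi_{T,M}\Big]
=\frac{\nu\big(\xi_T\alpha_u(\sum_v\beta_v-k)\big)}{\Pi(M)\,(c_j-k)}
=\frac{\nu(\xi_T\alpha_u)}{\Pi(M)}=E_0[\alpha_u\chi_{T,M}].
\]
The second identity is proved in the same way. There \eqref{eq:count} is applied
to the monomial $\xi_T\beta_v$, which has at most $w-2$ variables.
\end{proof}

\begin{proposition}\label{prop:design}
The function $f$ in \eqref{eq:f} has a design of order $d:=\lfloor w/24\rfloor$.
\end{proposition}

\begin{proof}
For a function $F$, let $F^0$ be obtained by setting to zero all $y_u$ and all
variables of the grids $H_g$. Put $E[F]:=E_0[F^0]$. Since $E_0[g^2]=0$ for
$g\in G$, we have $E[f]=-w\ne0$.

Let $C$ be a subcube of codimension at most $d$ with no zero of $f$. If
$\one_C^0=0$ there is nothing to prove. Otherwise $\one_C^0=\one_{C'}$, where
$C'$ is the subcube defined by the restrictions that $C$ puts on the variables
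of $G$. Let $\Gamma$ be the set of $g\in G$ such that $C$ fixes one of the new
variables of the grid $H_g$.

We claim that at every point of $C'$ some $g\in\Gamma$ is nonzero. Suppose that
all of them vanish at some point. As $C$ fixes at most $d\le w$ of the $y_u$, we
can choose $y$ consistently with $C$ so that $Y=0$. Fill in each $H_g$ with
$g\notin\Gamma$ from a perfect matching, and choose the remaining variables
consistently with $C$. All products $gh$ now vanish, so we have found a zero of
$f$ in $C$. This contradiction proves the claim.

It follows that $\one_{C'}=\sum_{g\in\Gamma}g\,p_g$, where
$p_g:=g/\sum_{g'\in\Gamma}g'^2$ on $C'$ and $p_g:=0$ elsewhere. The sum of
$|\Gamma|$ and the codimension of $C'$ is at most $d$, so $p_g$ is a
$5d$-junta. If $\deg p\le d$, then $\deg(p_gp^0)\le6d\le w/4$, and
$E[\one_Cp]=0$ by Lemma~\ref{lem:Gdesign}.
\end{proof}

\subsection{Lifting designs to pattern matrices}
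We now show that a design for $f$ prevents $S_f$ from splitting into a few
pieces of low rank that respect its zeros.

\begin{theorem}\label{thm:lifting}
Let $N$ be sufficiently large and $1\le d<N$, and suppose that
$f:\{0,1\}^N\to\RR$ has a design of order $d$. If $S_f=R_1+\cdots+R_r$, where
each $R_i$ has rank at most $d$ and vanishes wherever $S_f$ does, then
$r\ge N^{2d}/2$.
\end{theorem}

The proof combines two known techniques. One is Razborov's rank method
\cite{Raz}, in the form used by Pitassi and Robere \cite{PR} for monotone span
programs, where the supports of the summands are prescribed. The other is the
partition of a rectangle into spread pieces \cite{GLMWZ,GGKS,LMMPZ}, which we
extend from sets to vector-valued functions. We begin with a lemma on spread
sets, of the type used in \cite{LMMPZ}.

\begin{lemma}\label{lem:spread}
Let $N\ge2$, $1\le N'\le N$ and $\emptyset\ne V\subseteq[m]^{N'}$. Suppose that
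for every nonempty $I'\subseteq[N']$, at most $2N^{-4|I'|}|V|$ elements of $V$
have any given restriction to $I'$. Let $z\in\{0,1\}^{N'}$. For a uniformly
random table $b$, the probability that no $x\in V$ has $b[x]=z$ is at most
$\exp(-N^3/16)$.
\end{lemma}

\begin{proof}
We use Janson's inequality \cite[Theorem 2.14]{JLR}. It says that a random
subset with independent elements contains no member of a given family of sets
with probability at most $\exp(-\mu^2/(2\bar\Delta))$. Here $\mu$ is the
expected number of members that it contains, and $\bar\Delta$ is the expected
number of ordered pairs of intersecting members, possibly equal, that it
contains.

Take the random set $\{(i,a):b_{i,a}=z_i\}$ and the family of sets
$\{(i,x_i):i\in[N']\}$ for $x\in V$. Then $\mu=2^{-N'}|V|$. Two elements of $V$
that agree exactly on $I'$ contribute $2^{|I'|-2N'}$ to $\bar\Delta$. Therefore
\[
\frac{\bar\Delta}{\mu^2}\le\sum_{I'\ne\emptyset}2^{|I'|}\cdot2N^{-4|I'|}
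\le2\big((1+2N^{-4})^N-1\big)\le8N^{-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
We may assume that $r\le N^{2d}$. Write the design as
$E[F]=\sum_z\psi(z)F(z)$, and put $\varphi(z):=(-1)^{z_1+\cdots+z_N}\psi(z)$. The
Fourier coefficient of $\varphi F$ at the set $[N]\setminus I$ is
$2^{-N}E\big[F\cdot(-1)^{\sum_{i\in I}z_i}\big]$. Hence
\begin{equation}\label{eq:deg}
\deg(\varphi f)=N\quad\text{and}\quad\deg(\varphi\one_C)\le N-d-1
\end{equation}
for every subcube $C$ of codimension at most $d$ that contains no zero of $f$.
Let $A:=S_\varphi$, and let $\circ$ denote the entrywise product. We will find a
set of columns on which $A\circ S_f$ has full row rank while every $A\circ R_i$
has small rank.

\smallskip\noindent{\em Step 1: partitioning the rows.}
Fix one summand $R$, and write $R(x,b)=\langle a(x),a'(b)\rangle$ with vectors
in $\RR^d$. Start with $U:=[m]^N$. As long as $|U|\ge m^NN^{-2d}$, choose
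$I\subseteq[N]$, $\bar x\in[m]^I$ and a subspace $W\subseteq\RR^d$ to maximize
\[
|V|\cdot N^{4|I|}\cdot2^{-\dim W},\qquad\text{where }
V:=\{x\in U:x_I=\bar x,\ a(x)\in W\}.
\]
Call $V$ a {\em piece}, remove it from $U$, and repeat. Comparison with the
choice $I=\emptyset$, $W=\RR^d$ shows that
\begin{equation}\label{eq:size}
|V|\,N^{4|I|}\ge m^N(2N^2)^{-d}.
\end{equation}
Since $|V|\le m^NN^{-8|I|}$, this gives $|I|\le d$. Maximality also gives two
further properties.
\begin{enumerate}
\item[(a)] For $I'$ disjoint from $I$, at most $N^{-4|I'|}|V|$ elements of $V$
have any given restriction to $I'$.
\item[(b)] For each proper subspace $W'\subset W$, at least half of the $x\in V$
have $a(x)\notin W'$.
\end{enumerate}
At the end, fewer than $m^NN^{-2d}$ rows lie in no piece.

\smallskip\noindent{\em Step 2: discarding a few columns.}
Consider a summand, one of its pieces $V$ with data $(I,\bar x,W)$, a zero $z$
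of $f$, and a proper subspace $W'\subset W$ that is spanned by some of the
vectors $a(x)$. We allow $W'=\{0\}$. By (a) and (b), Lemma~\ref{lem:spread}
applies to $\{x\in V:a(x)\notin W'\}$ on the coordinates outside $I$. So, except
for a fraction $\exp(-N^3/16)$ of the tables $b$,
\begin{equation}\label{eq:good}
\text{some $x\in V$ with $a(x)\notin W'$ has $b_{i,x_i}=z_i$ for all $i\notin I$.}
\end{equation}
Call $b$ {\em good} if \eqref{eq:good} holds for all choices of the summand,
$V$, $z$ and $W'$. The number of choices is at most
$N^{2d}\cdot m^N\cdot2^N\cdot(m^N+1)^d=\exp(O(N^2\log N))$. For large $N$, the
fraction of tables that are not good is therefore less than $2^{-N}$. From now
on all matrices are restricted to the good columns.

\smallskip\noindent{\em Step 3: each $A\circ R$ has small rank.}
Fix a piece $V$ of $R$ with data $(I,\bar x,W)$. For $\gamma\in\{0,1\}^I$ put
$C_\gamma:=\{z:z_I=\gamma\}$, and consider the block with rows in $V$ and with
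the columns $b$ that satisfy $b[\bar x]=\gamma$.

Suppose that $C_\gamma$ contains a zero $z$ of $f$, and let $b$ be a column of
the block. The vectors $a(x)$ with $x\in V$ and $b[x]=z$ span $W$, since
otherwise \eqref{eq:good} would fail for their span $W'$. For all these $x$ we
have $S_f(x,b)=0$, and hence $R(x,b)=0$. So $a'(b)$ is orthogonal to $W$, and $R$
vanishes on the whole block.

Suppose instead that $C_\gamma$ contains no zero of $f$. Let $\varphi_\gamma$ be
the restriction of $\varphi$ to $C_\gamma$, a function of $N-|I|$ variables. The
function $\varphi\one_{C_\gamma}$ is the product of $\varphi_\gamma$ and a
polynomial of degree exactly $|I|$ in the other variables. So
$\deg\varphi_\gamma\le N-|I|-d-1$ by \eqref{eq:deg}. On the block, each row of
$A$ is thus a combination of monomials $\prod_{i\in I'}b_{i,x_i}$, with $I'$
disjoint from $I$ and of size at most $N-|I|-d-1$. The number of such monomials
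is at most
\[
\sum_{j>d}\binom{N-|I|}{j}m^{N-|I|-j}\le2m^{N-|I|}(N/m)^{d+1}.
\]
Taking the entrywise product with $R$ multiplies the rank by at most $d$.

By \eqref{eq:size}, $m^{N-|I|}\le|V|(2N^2)^dN^{-4|I|}$. Summing over the
$2^{|I|}$ blocks, the rank of $A\circ R$ on the rows in $V$ is at most
\[
2^{|I|}\cdot d\cdot2|V|(2N^2)^dN^{-4|I|}N^{-7(d+1)}
\le|V|\cdot\frac{2d}{N^7}\Big(\frac{2}{N^5}\Big)^d\le|V|N^{-2d}.
\]
Adding up the pieces and the leftover rows gives
$\rank(A\circ R)\le2m^NN^{-2d}$.

\smallskip\noindent{\em Step 4: $A\circ S_f$ has full row rank.}
Row $x$ of $A\circ S_f$ is the multilinear polynomial $(\varphi f)(b[x])$ in the
entries of $b$. By \eqref{eq:deg}, its part of degree $N$ is a nonzero multiple
of $\prod_ib_{i,x_i}$, and these monomials are distinct for distinct $x$. So any
nontrivial combination of rows is a nonzero multilinear polynomial of degree
$N$. Such a polynomial is nonzero on at least a fraction $2^{-N}$ of the Boolean
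points, and hence on some good column. Thus $\rank(A\circ S_f)=m^N$.

\smallskip
Since $A\circ S_f=\sum_iA\circ R_i$, we conclude that
$m^N\le2r\,m^NN^{-2d}$.
\end{proof}

\subsection{The separation}
We can now put the two halves together. We have not tried to optimize the
exponents.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w$ be large and let $f$ be as in \eqref{eq:f}. For a table
$b\in\{0,1\}^{N\times m}$, let $p_b\in\{0,1\}^n$ list the values of all
nonconstant multilinear monomials of degree at most $9$ in the entries of $b$.
Since $Nm=N^9=\Theta(w^{63})$, we have $n=\Theta(w^{567})$. Let $P$ be the convex
hull of the $p_b$.

As $\deg f\le9$, for each $x\in[m]^N$ there is an affine function $\ell_x$ with
$\ell_x(p_b)=f(b[x])$. Its coefficients are those of $f$, which are integers of
size $O(w^7)$. These functions define $Q$. Because $f$ is nonnegative and has
zeros, $P\subseteq Q$ and each inequality is tight on $P$. The slack matrix of
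the pair is $S_f$.

For (1), let $D\ge1$ be the least integer with $w^D\ge\log_2(1/\eps)$, so that
$w^D\le w\log_2(1/\eps)$. We have $2Nm+1\le w^{64}$ for large $w$. By
Proposition~\ref{prop:upper} and Lemma~\ref{lem:junta},
\[
\rank_+(S_f+\eps J)\le w^{64(D+9)}\le w^{640}(\log_2(1/\eps))^{64}.
\]
Since $w^{640}+n\le n^2$ for large $w$, Lemma~\ref{lem:pair}(1) gives the claim
with $c'=64$.

For (2), take $c=1/600$, so that $n^c\le d=\lfloor w/24\rfloor$ for large $w$. By
Lemma~\ref{lem:pair}(2), $S_f$ is a sum of $r$ nonnegative matrices of rank at
most $d$. Being nonnegative, they vanish wherever $S_f$ does.
Proposition~\ref{prop:design} and Theorem~\ref{thm:lifting} give
$r\ge N^{2d}/2\ge2^{n^c}$.
\end{proof}

\begin{remark}
The error in Theorem~\ref{thm:main}(1) can also be measured by dilation, as in
\cite{GPT2}. At the centroid of the vertices of $P$, every $\ell_x$ equals the
mean of $f$. This mean is at least $1$ for large $w$, since $Y$ has mean zero and
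each term $g^2h^2$ has mean at least $2^{-9}$. After moving the centroid to the
origin we therefore have $Q_\eps\subseteq(1+\eps)Q$.
\end{remark}

\begin{remark}\label{rem:barrier}
By \eqref{eq:exactcert}, $f$ is positive exactly where some product $gh$ is
nonzero. So $S_f$ has the same zero pattern as a matrix of nonnegative rank at
most $(2Nm+1)^9$, and no argument based on the zero pattern gives a
superpolynomial bound for it. By Theorem~\ref{thm:main}(1), the same is true of
any argument that tolerates entrywise errors of size $2^{-\mathrm{poly}(n)}$.
\end{remark}

\section{Polymatroids and curved cones}\label{sec:curved}

In this section we describe polytopes exactly by using a few curved constraints.
Let $\rho:[0,2]\to\RR$ be increasing and twice continuously differentiable, with
\[
\rho(0)=0\quad\text{and}\quad-9\sigma\le\rho''\le-\sigma\quad
\text{for some }\sigma>0 .
\]
Both $\sqrt{1+\alpha}-1$ and $\log(1+\alpha)$ qualify. Let
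$a\in[1/n,2/n]^n$, and write $a(T):=\sum_{i\in T}a_i$. Define the polymatroid
\[
P_\rho(a):=\{y\in\RR^n_+:\ y(T)\le\rho(a(T))\ \text{ for all }T\subseteq[n]\}.
\]
It is an $n$-dimensional polytope. For $T\ne\emptyset$, the vector with entries
$a_i\rho(a(T))/a(T)$ for $i\in T$ and zero elsewhere lies in $P_\rho(a)$, by
concavity. Hence
\begin{equation}\label{eq:support}
\max\{y(T):y\in P_\rho(a)\}=\rho(a(T)).
\end{equation}

\subsection{Efficient representation}
Put $\delta:=1/(7n)$, and for $0\le k\le14n$ put $s_k:=k\delta$ and
$\lambda_k:=\rho'(s_k)$. The next result replaces the $2^n$ inequalities by
$14n$ copies of the region under the graph of $\rho$, with no loss.

\begin{proposition}\label{prop:curved}
A vector $y\in\RR^n_+$ lies in $P_\rho(a)$ if and only if for each
$k=1,\dots,14n$ there are $\alpha_k\in[0,2]$ and $\beta_k\le\rho(\alpha_k)$ such
that
\begin{equation}\label{eq:curved}
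\sum_{i=1}^n\max\{y_i-\lambda a_i,0\}\le\beta_k-\lambda\alpha_k
\qquad\text{for }\lambda\in\{\lambda_{k-1},\lambda_k\}.
\end{equation}
\end{proposition}

\begin{proof}
The left side of \eqref{eq:curved} equals $\max_T(y(T)-\lambda a(T))$.

Suppose that \eqref{eq:curved} holds, and fix $T$. Choose $k$ with
$a(T)\in[s_{k-1},s_k]$, and put $\lambda:=\rho'(a(T))$. The inequality
$y(T)-\lambda a(T)\le\beta_k-\lambda\alpha_k$ is affine in $\lambda$ and holds at
$\lambda_{k-1}$ and $\lambda_k$, so it holds at this $\lambda$ too. By concavity,
\[
y(T)\le\rho(\alpha_k)+\lambda(a(T)-\alpha_k)\le\rho(a(T)).
\]

Conversely, let $y\in P_\rho(a)$ and fix $k$. For $j\in\{k-1,k\}$ put
\[
T_j:=\{i:y_i>\lambda_ja_i\},\qquad F_j(\alpha):=\rho(\alpha)-\lambda_j\alpha .
\]
At $\lambda=\lambda_j$ the left side of \eqref{eq:curved} is
$y(T_j)-\lambda_ja(T_j)\le F_j(a(T_j))$. So it suffices to find $\alpha$ with
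$F_j(\alpha)\ge F_j(a(T_j))$ for both $j$, and to take $\alpha_k=\alpha$ and
$\beta_k=\rho(\alpha)$.

If $T_{k-1}=T_k$, take $\alpha=a(T_k)$. Otherwise one of the two sets strictly
contains the other, so $|a(T_k)-a(T_{k-1})|\ge1/n=7\delta$. Then
$|a(T_j)-s_j|\ge3\delta$ for one of the two indices $j$. Let $j'$ be the other
index, and take $\alpha=s_{j'}$. This point maximizes $F_{j'}$. Since
$F_j'(s_j)=0$, the bounds on $\rho''$ also give
\[
F_j(s_{j'})\ge F_j(s_j)-\tfrac92\sigma\delta^2
=F_j(s_j)-\tfrac12\sigma(3\delta)^2\ge F_j(a(T_j)).\qedhere
\]
\end{proof}

With one new nonnegative variable for each maximum, \eqref{eq:curved} becomes a
system of $O(n^2)$ linear inequalities. It forces $\beta_k\ge0$, so all variables
are nonnegative. For $\rho(\alpha)=\sqrt{1+\alpha}-1$, the constraint
$\beta_k\le\rho(\alpha_k)$ reads $(1+\beta_k)^2\le1+\alpha_k$ and uses one copy
of $\SOC_3$. For $\rho(\alpha)=\log(1+\alpha)$ it reads
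$(\beta_k,1,1+\alpha_k)\in\EXP$. This gives the lifts claimed in
Theorem~\ref{thm:curved}.

\subsection{Lower bounds}
For $\theta\in[1,4/3]$ take $a_i:=\theta(1+2^{i-1-n})/n$, which lies in
$[1/n,2/n]$. Then $a(T)=\theta\kappa_T$, where the $\kappa_T$ for
$T\ne\emptyset$ are $M:=2^n-1$ distinct positive rational numbers.

Since $\sqrt{1+\theta\kappa_T}$ is algebraic over $\QQ(\theta)$, the
transcendence degree argument of \cite{FRT,GRT} gives nothing in the square root
case. There we use instead the dimension count of Shoup and Smolensky \cite{SS}.

\begin{proof}[Proof of Theorem~\ref{thm:curved}]
It remains to prove the lower bounds. A lift
$\pi(\{z\in K:Bz=\bar b\})$ of an $n$-dimensional polytope, with $K\subset\RR^D$
and with independent rows in $B$, has $D\ge n$. So $B$, $\bar b$ and $\pi$ have
at most $D^2+D+nD\le3D^2$ entries in total. Call these entries the {\em data}.

(1) Let $P':=P_\rho(a)$ with $\rho(\alpha)=\sqrt{1+\alpha}-1$ and $\theta$
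transcendental, for instance $\theta=e/\sqrt5$. The polynomials $1+\kappa_Tt$
are pairwise non-associate irreducibles in $\QQ[t]$. So no nonempty product of
distinct numbers $1+\theta\kappa_T$ is a square in $\QQ(\theta)$. Their square
roots therefore generate an extension of degree $2^M$, and the products
\begin{equation}\label{eq:products}
\prod_{T\in\mathcal T}\sqrt{1+\theta\kappa_T},
\qquad\mathcal T\text{ a family of nonempty subsets of }[n],
\end{equation}
are $2^M$ numbers that are linearly independent over $\QQ$.

Suppose that $P'$ has an $\RR^r_+$-lift. We may assume $r\le2^n$. The maximum in
\eqref{eq:support} is attained at a basic feasible solution of the lift. By
Cramer's rule, $\sqrt{1+\theta\kappa_T}=u_T/v_T$, where $u_T$ and $v_T\ne0$ are
values of integer polynomials of degree at most $r+1$ in the data. After
multiplication by $\prod_Tv_T$, every product \eqref{eq:products} is the value of
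an integer polynomial of degree at most $(r+1)M$ in the data. Counting monomials
gives
\[
2^M\le\big((r+1)M+1\big)^{3r^2}\le2^{6nr^2},
\]
so $r^2\ge M/(6n)$.

(2) Let $\rho(\alpha)=\log(1+\alpha)$. We claim that for all but countably many
$\theta$, the $M$ numbers $\log(1+\theta\kappa_T)$ are algebraically independent
over $\QQ$. Otherwise a single nonzero rational polynomial $\Phi$ vanishes at them
for infinitely many $\theta\in[1,4/3]$, and hence identically in $\theta$ by
analyticity. Analytic continuation around the point $-1/\kappa_T$ adds
$2\pi\sqrt{-1}$ to the logarithm indexed by $T$ and leaves the others unchanged.
So $\Phi$ vanishes on a translate of $(2\pi\sqrt{-1}\,\mathbb Z)^M$. This forces
$\Phi=0$, a contradiction.

Let $P'':=P_\rho(a)$ for such a $\theta$, and consider a $K$-lift with
$K\subset\RR^D$ semialgebraic over $\QQ$. By \eqref{eq:support}, each number
$\log(1+\theta\kappa_T)$ is defined by a first order formula over the reals with
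the data as parameters. By the Tarski--Seidenberg theorem it is algebraic over
the field generated by the data. Hence $M\le3D^2$. For the cone of psd matrices
of order $r$ we have $D=r(r+1)/2$, which gives $r=\Omega(2^{n/4})$.
\end{proof}

Three cases are not settled here. Theorem~\ref{thm:main} concerns a nested pair,
and we do not know whether $Q$ can be taken equal to $P$. Its lower bound does
not extend to psd blocks of arbitrary order, because Theorem~\ref{thm:lifting}
bounds the ranks of the summands. Finally, the proof of
Theorem~\ref{thm:curved} depends on irrational coordinates, and it says nothing
about whether second order cones can give superpolynomial savings over linear
lifts for $0/1$ polytopes.

\end{document}
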